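\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bbm,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\def\kk{\mathbbm{k}}
\def\ot{\otimes}
\def\vps{\varepsilon}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\vol{\operatorname{vol}}
\def\tr{\operatorname{tr}}
\def\HH{\mathrm{H}}
\def\bH{\mathbf{H}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cT{\mathcal{T}}
\newcommand{\sca}[1]{\langle #1\rangle}

\begin{document}
\title[Hopf algebras of polynomial growth]{\bf The Artin-Schelter Gorenstein property of Hopf algebras of polynomial growth and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

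\begin{abstract}
Every noetherian Hopf algebra, and every affine Hopf domain, whose growth is equivalent to a polynomial is shown to be Artin-Schelter Gorenstein. Applications are given to dualising complexes and the twisted Calabi-Yau property.
\end{abstract}
\maketitle

\section*{Introduction}
Larson and Sweedler \cite{LS} showed that every finite-dimensional Hopf algebra is Frobenius. In infinite dimension the natural substitute is the Artin-Schelter (AS) Gorenstein condition of Definition \ref{AS}. It can fail: if $H$ is the free algebra on two primitive elements, then $\Ext^1_H(\kk,H)$ is infinite-dimensional.

When it holds, the condition provides homological integrals \cite{LWZ} and, for noetherian Hopf algebras, rigid dualising complexes and Radford's $S^4$ formula \cite{BZ}. L\"u, Oh, Wang and Yu \cite{LOWY} also deduced from it that the antipode is bijective, which Sciandra \cite{Sc} has since proved for all noetherian Hopf algebras. The problem behind these results goes back to Brown and Goodearl \cite{BG} and is recorded in \cite[Question E]{Br}.

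\begin{question}(Brown)\label{Brown}
Must a noetherian Hopf algebra be AS-Gorenstein?
\end{question}

Wu and Zhang \cite{WZ} gave a positive answer for affine PI Hopf algebras, and Huang, Tang, Wang and Zhang \cite{HTWZ} recently removed the word ``affine''. The standard quantum groups are treated through their explicit structure (see \cite{BZ}). For group algebras polynomial growth suffices, by Gromov's theorem \cite{Gr}, but no structure theorem of that kind is known for Hopf algebras. The main result below obtains the homological conclusion directly from the growth.

\begin{thm}\label{Main}
Let $H$ be an affine Hopf algebra of finite left uniform dimension, and let $W$ be a finite-dimensional generating subspace containing $1$. Suppose one of the following holds.
\begin{itemize}
\item[(i)] The ratios $\dim W^{2r}/\dim W^r$ are bounded.
\item[(ii)] $H$ is a finitely presented algebra, and $\log\dim W^r/\log r$ has a finite limit.
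\end{itemize}
Then the trivial module has a resolution by finitely generated projective modules, and $H$ is AS-Gorenstein.
\end{thm}

Neither condition depends on $W$. We say that an affine algebra has \emph{polynomial growth} if $\dim W^r$ lies between two positive multiples of $r^\delta$ for some real $\delta\ge0$. This implies (i). It holds, for instance, whenever the Gelfand-Kirillov dimension is finite and $\sum_r(\dim W^r)t^r$ is rational. The field is arbitrary, and nothing is assumed about the coradical, the centre or any associated graded ring.

\begin{cor}\label{Noeth}
Every noetherian Hopf algebra of polynomial growth is AS-Gorenstein. So is every finitely presented noetherian Hopf algebra whose Gelfand-Kirillov dimension is finite and is a limit, rather than only an upper limit.
\end{cor}

Since the finiteness of the resolution is part of the conclusion, the theorem applies even where noetherianity is not known.

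\begin{cor}\label{Domain}
Every affine Hopf domain of polynomial growth is AS-Gorenstein. It is twisted Calabi-Yau if and only if its global dimension is finite.
\end{cor}

Question \ref{Brown} is not settled here for Hopf algebras of infinite Gelfand-Kirillov dimension, or for those of finite dimension that satisfy neither (i) nor (ii).

The proof studies finitely generated pieces of the bar resolution, which play the role of Rips complexes. Tilings of free modules show that their cohomology at a given scale is small and not zero (Lemmas \ref{Rank} and \ref{Vanish}). A class of least degree then generates a finite-dimensional module. This forces Poincar\'e duality at that scale (Proposition \ref{Local}), and the duality passes from each scale to the next.

Several of the ideas come from group theory. The tilings are linear analogues of those of Ornstein and Weiss \cite{OW}. Lemma \ref{Vanish} is modelled on bounds for the asymptotic dimension of graphs \cite{Pa,BY}, and Lemma \ref{Cover} on Ruzsa's covering lemma. Lemma \ref{Farrell} localises an argument of Farrell \cite{Fa}. Ultrapowers are used as in van den Dries and Wilkie \cite{DW}. F\o lner subcoalgebras were studied by Bartholdi \cite{Ba}.

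\section{Preliminaries}
We work over a field $\kk$ and use sumless Sweedler notation. Modules are left modules unless stated otherwise, and tensor products of modules carry the diagonal action. The trivial module is written $\kk$.

\begin{defn}(cf. \cite{BZ})\label{AS}
A Hopf algebra $H$ is \emph{AS-Gorenstein} of dimension $d$ if ${}_HH$ has injective dimension $d<\infty$, the space $\Ext^i_H(\kk,H)$ is zero for $i\ne d$ and one-dimensional for $i=d$, and the same holds for right modules.
\end{defn}

We use the following known results.

\begin{lem}\label{Known}
Let $H$ be a Hopf algebra of finite left uniform dimension.
\begin{itemize}
\item[(i)] \cite[Theorem 6.1]{Sc} The antipode $S$ is bijective.
\item[(ii)] \cite[Theorem 3.2]{ZZ} For $0\ne x\in H$ there is $\mu>0$ such that $\dim(xW)\ge\mu\dim W$ for all finite-dimensional right coideals $W$.
\end{itemize}
\end{lem}

\begin{lem}\cite{FR,IQS}\label{NC}
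Let $\mathcal L$ be a space of linear maps $W\to W'$ between finite-dimensional spaces. If $\dim\mathcal L(Z)\ge\dim Z$ for all subspaces $Z\subseteq W$, then $\mathcal L\ot M_N(\kk)$ contains an injective map for some $N\ge1$.
\end{lem}

Until the end of Section 3, $H$ satisfies the hypotheses of Theorem \ref{Main}. By \cite{LS} we may assume that $H$ is infinite-dimensional. Fix a finite-dimensional generating subcoalgebra $C$ containing $1$. For real $r\ge0$ put
$$H_r=C^{\lfloor r\rfloor},\qquad \vol(r)=\dim H_r.$$
Each $H_r$ is a subcoalgebra. Fix an integer $c\ge2$ with $S^j(C)\subseteq H_c$ for $|j|\le2$, so that $S^j(H_r)\subseteq H_{cr}$. The function $\vol$ is polynomially bounded, and hence
\begin{equation}\label{Folner}
\liminf_{l\to\infty}\vol(l+s)/\vol(l)=1\quad\text{for every }s.
\end{equation}

\begin{defn}
A \emph{based module} is a free module $F=H\ot\bar F$ with a specified generating space $\bar F$, called its basis. Put $F(r)=H_r\bar F$. A homomorphism $f:F\to F'$ has \emph{width} at most $r$ if $f(\bar F)\subseteq F'(r)$. The width of a complex is that of its differential.
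\end{defn}

If $F$ has finite rank, then $F^\vee=\Hom_H(F,H)$ is a based right module, and $F^\vee(r)$ consists of the maps of width at most $r$. Transposition preserves widths, and $F^{\vee\vee}=F$. A \emph{cocycle on} a complex $U$ means a cocycle of $U^\vee$. Everything below has a version for right modules. A right module also becomes a left module through $S$, and this changes widths by a factor of at most $c$.

In a tensor product of two modules we have
\begin{equation}\label{Twist}
a\ot hx=h_2\cdot(S^{-1}(h_1)a\ot x),\qquad ha\ot x=h_1\cdot(a\ot S(h_2)x).
\end{equation}
So for any module $A$, the module $A\ot F$ is based, with basis $A\ot\bar F$ and $(A\ot F)(r)=A\ot F(r)$. Likewise $F\ot A$ is free on $\bar F\ot A$.

Let $F$ have finite rank. For $u\in F^\vee$ and $\lambda\in A^*$ define
$$u_\lambda:A\ot F\to H,\qquad u_\lambda(a\ot x)=\lambda\bigl(S^{-1}(u(x)_1)a\bigr)u(x)_2.$$
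This is $1\ot u$ followed by the homomorphism $A\ot H\to H$ that sends $a\ot1$ to $\lambda(a)$. In the other direction, let $\psi:A\ot F\to H$ be a homomorphism of finite width and let $a\in A$. For $x\in F$ write $\psi(-\ot x)=\sum\lambda\ot y\in A^*\ot H$, and put
$$(\tr_a\psi)(x)=\sum\lambda\bigl(S^{-2}(y_1)a\bigr)y_2.$$

\begin{lem}\label{Trace}
The map $\tr_a\psi$ is $H$-linear and natural in $F$, and $\tr_a(u_\lambda)=\lambda(a)u$. If $\psi$ has width at most $L$, then so does $\tr_a\psi$, and $\tr_a\psi=0$ whenever $\psi$ vanishes on $H_{cL}a\ot\bar F$.
\end{lem}
\begin{proof}
By \eqref{Twist}, $\psi(a'\ot hx)=\sum\lambda(S^{-1}(h_1)a')h_2y$. Linearity and the formula for $\tr_a(u_\lambda)$ both follow from the identity $S^{-1}(h_1)S^{-2}(h_2)=\vps(h)$. The other statements are immediate from the definition.
\end{proof}

Let $B\to\kk$ be the bar resolution, with $B_j=H\ot H^{\ot j}$. It has the linear contraction $\kappa(h\ot b)=1\ot h\ot b$. For $r\ge1$ let $B^r\subseteq B$ be the subcomplex with bases
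$$\bar B^r_j=\sum_{r_1+\dots+r_j\le r}H_{r_1}\ot\cdots\ot H_{r_j}.$$
Its terms have finite rank, its width is at most $r$, and $\kappa(B^r_j(s))\subseteq\bar B^{r+s}_{j+1}$. Expanding words in $C$ gives
\begin{equation}\label{Deg0}
H_s\cap\ker\vps\subseteq d(B^1_1(s)).
\end{equation}
A $0$-cocycle on $B^r$ is a left integral $y\in H$. Then $S(y)H=\kk S(y)$, so $y=0$ by Lemma \ref{Known}(ii).

\section{A tiling lemma for Hopf algebras}
In this section we cut a free module into copies of $H_R$, and use tensor powers of the result to deform complexes.

\begin{lem}\label{Stable}
Let $W,W'$ be nonzero finite-dimensional subcoalgebras of $H$. For every subspace $Z\subseteq W$ we have
$$\dim(ZW')/\dim W'\ge\dim Z/\dim W.$$
\end{lem}
\begin{proof}
Let $\theta$ be the minimum of $\dim(ZW')/\dim Z$ over $0\ne Z\subseteq W$, and let $W_0$ be a minimiser of largest dimension. For a finite-dimensional space $N$ and $Z\subseteq W\ot N$, put $f(Z)=\dim(ZW')-\theta\dim Z$, where $W'$ multiplies the first factor. On subspaces of $W$ the function $f$ takes finitely many values. So there is $\mu>0$ with $f(Z)\ge\mu\dim(Z/W_0)$ whenever $W_0\subseteq Z\subseteq W$.

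A full flag in $N$ filters any $Z\subseteq W\ot N$ with subquotients $Z_j\subseteq W$, and $f(Z)\ge\sum f(Z_j)\ge0$. Moreover $f$ is submodular and $f(W_0\ot N)=0$. Therefore
\begin{equation}\label{Gap}
f(Z)\ge f(Z+W_0\ot N)\ge\mu\dim\bigl(\text{image of $Z$ in }(W/W_0)\ot N\bigr).
\end{equation}

Take $Z=\Delta(W_0)(1\ot H_l)$, which has dimension $\dim W_0\cdot\vol(l)$, and choose $s$ with $S(W')\subseteq H_s$. By \eqref{Twist}, $ZW'\subseteq\Delta(W_0W')(1\ot H_{l+s})$. Hence
$$f(Z)\le\dim(W_0W')\bigl(\vol(l+s)-\vol(l)\bigr).$$
Let $w\in W_0$, let $g\in W^*$ vanish on $W_0$, and put $x=g(w_1)w_2$. Then $xH_l\subseteq(g\ot1)(Z)$. By \eqref{Gap} and \eqref{Folner} we get $\liminf_l\dim(xH_l)/\vol(l)=0$, so $x=0$ by Lemma \ref{Known}(ii). Thus $W_0$ is a right coideal. The same argument with the opposite coproduct shows that it is a left coideal.

So $W_0$ is a nonzero subcoalgebra, and it contains the entries of the matrix of a nonzero comodule, say of dimension $k$. This matrix is invertible over $H$, so multiplication by it embeds $W'^{\oplus k}$ in $(W_0W')^{\oplus k}$. Hence $\theta\ge\dim W'/\dim W_0\ge\dim W'/\dim W$.
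\end{proof}

\begin{lem}\label{Tile}
Let $R\ge1$, $s\ge0$ and $\eta>0$. There are a module $A$, finite-dimensional subspaces $A_0\ne0$ and $T$ of $A$, and a linear section $\sigma:A\to H_R\ot A$ of the action map, with the following properties. Put $A_1=H_sA_0$ and
$$G(r)=\{a\in A:\sigma(ha)=(h\ot1)\sigma(a)\text{ for all }h\in H_r\}.$$
\begin{itemize}
\item[(i)] $\sigma(A_1)\subseteq H_R\ot T$ and $\dim T\le2\dim A_0/\vol(R)$.
\item[(ii)] For $0\le r\le R$, the codimension of $A_1\cap G(r)$ in $A_1$ is at most $\bigl(1-\vol(R-r)/\vol(R)+\eta\bigr)\dim A_0$.
\end{itemize}
\end{lem}
\begin{proof}
Put $p=\vol(l)$ and $q=\vol(R)$, with $l$ to be chosen. Let $\mathcal L$ be the space of right multiplications $H_R\to H_{R+l}$ by elements of $H_l$. By Lemma \ref{Stable}, the space $\mathcal L\ot\Hom(\kk^p,\kk^q)$ satisfies the hypothesis of Lemma \ref{NC}. So for some $N$ there is a subspace $T_0$ of $A_0=H_l^{\oplus Nq}$, of dimension $Np$, such that the action map $H_R\ot T_0\to A=H^{\oplus Nq}$ is injective. Note that $\dim H_RT_0=\dim A_0$.

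Let $T_1$ be a complement to $H_RT_0$ in $A_2=H_{l+R+s}^{\oplus Nq}$. By \eqref{Folner} we can choose $l$ so that $\dim T_1\le\min(\eta,1/q)\dim A_0$. Define $\sigma(wt)=w\ot t$ for $w\in H_R$ and $t\in T_0$. Define $\sigma(a)=1\ot a$ on $T_1$ and on a complement to $A_2$. Then (i) holds with $T=T_0+T_1$, and (ii) holds because $H_{R-r}T_0\subseteq G(r)$.
\end{proof}

\begin{lem}\label{Cover}
Let $M$ be a module with subspaces $M_0$ and $G$, where $M_0$ is finite-dimensional. Put $G[r]=\{x\in M:H_rx\subseteq G\}$ and $M_1=H_{L+c\rho}M_0$, where $L\ge0$ and $\rho\ge1$. Then
$$\dim\frac{M_0}{M_0\cap G[L]}\le\frac{2\vol(L+c\rho)}{\vol(\rho)}\,\dim\frac{M_1}{M_1\cap G[\rho]}.$$
\end{lem}
\begin{proof}
Apply Lemma \ref{Tile} with $R=\rho$ and $s=L$. Let $H$ act on $\Hom_\kk(A,M)$ by $(h\cdot f)(a)=h_1f(S(h_2)a)$. Consider the maps $f:A\to M_0$ such that $(h\cdot f)(T)\subseteq G[\rho]$ for all $h\in H_{L+c\rho}$. They form a subspace of $\Hom_\kk(A,M_0)$ of codimension at most
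$$\vol(L+c\rho)\cdot\dim T\cdot\dim\bigl(M_1/(M_1\cap G[\rho])\bigr).$$
We have $g(wt)=w_2(S^{-1}(w_1)\cdot g)(t)$ for every $g$, and $A_1\subseteq H_\rho T$. So such an $f$ satisfies $(h\cdot f)(A_1)\subseteq G$ for $h\in H_L$. Since $hf(a)=(h_1\cdot f)(h_2a)$, it follows that $f(A_0)\subseteq G[L]$. This last condition has codimension $\dim A_0\cdot\dim(M_0/(M_0\cap G[L]))$. Now compare the two codimensions.
\end{proof}

We turn to the deformation. Keep the data of Lemma \ref{Tile}, write $A^j=A^{\ot j}$, and put
$$G_j(r)=\sum_{i=1}^jA^{i-1}\ot G(r)\ot A^{j-i}.$$
Then $H_sG_j(r+s)\subseteq G_j(r)$. For a \emph{linear} map $f:M\to M'$ between modules, define $\tilde f:A\ot M\to A\ot M'$ by
$$\tilde f(a\ot y)=\sum w_1\cdot\bigl(t\ot f(S(w_2)y)\bigr),\qquad\text{where }\sigma(a)=\sum w\ot t.$$
If $g$ is $H$-linear, then $\tilde g=1\ot g$ and $\widetilde{gf}=(1\ot g)\tilde f$. For arbitrary $f$,
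\begin{equation}\label{Equiv}
\tilde f(h\cdot(a\ot y))=h\cdot\tilde f(a\ot y)\qquad(h\in H_r,\ a\in G(r)).
\end{equation}

Let $U^0\to U^1\to\cdots$ be chain maps between complexes of based modules, and write $\iota$ for any of their composites. Suppose $U^0$ has width at most $\rho$. Let $\kappa_j:U^j_j\to U^{j+1}_{j+1}$ be linear maps for $j\ge0$, and put $\pi_j=\iota-d\kappa_j$. Maps will be extended by the identity on additional left-hand factors $A$. Starting from $\zeta_{-1}=0$, define homomorphisms
\begin{align*}
e_j&=\iota-\zeta_{j-1}d:\ A^j\ot U^0_j\to A^j\ot U^j_j,\\
\zeta_j&:\ A^{j+1}\ot U^0_j\to A^{j+1}\ot U^{j+1}_{j+1},\qquad \zeta_j=\tilde\kappa_je_j\text{ on the basis},\\
\varphi_j&=\iota e_j-d\zeta_j.
\end{align*}
Then $\varphi_j=\tilde\pi_je_j$ on the basis, and
\begin{equation}\label{Homotopy}
\iota=\zeta_{j-1}d+d\zeta_j+\varphi_j,\qquad e_jd=\iota d,\qquad de_{j+1}=\varphi_jd.
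\end{equation}
If $e_j$ has width at most $w$ and $\kappa_j$ maps $U^j_j(w+cR)$ into $U^{j+1}_{j+1}(w')$, then $\zeta_j$ has width at most $w'+R$. In particular these bounds on the widths do not depend on $s$, $\eta$ or $A$.

\begin{lem}\label{Support}
Let $w_j$ bound the widths of $e_j$ and of $\iota d:U^0_{j+1}\to U^j_j$. Suppose $\pi_0$ kills $d(U^0_1(cR))$, and $\pi_j$ kills the cycles in $U^j_j(w_j+cR)$ for $1\le j\le m$. Then $\varphi_m$ vanishes on $A\ot G_m(2cm\rho)\ot\bar U^0_m$.
\end{lem}
\begin{proof}
We prove two statements by a simultaneous induction:
\begin{itemize}
\item[(a$_j$)] $\varphi_j$ vanishes on $A\ot G_j(2cj\rho)\ot\bar U^0_j$;
\item[(b$_j$)] $\varphi_jd$ vanishes on $G_{j+1}(2c(j+1)\rho)\ot\bar U^0_{j+1}$.
\end{itemize}
Statement (a$_0$) is vacuous. Assume (b$_{j-1}$). As $de_j=\varphi_{j-1}d$, the map $e_j$ sends $G_j(2cj\rho)\ot\bar U^0_j$ to cycles. The hypothesis on $\pi_j$ then gives (a$_j$).

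Assume (a$_j$), and let $a\in A$, $a'\in A^j$ and $x\in\bar U^0_{j+1}$. By \eqref{Twist},
$$a\ot a'\ot dx\in H_\rho\cdot(H_{c\rho}a\ot H_{c\rho}a'\ot\bar U^0_j).$$
If $a'\in G_j(2c(j+1)\rho)$, this element is killed by $\varphi_j$, by (a$_j$). If $a\in G(2c(j+1)\rho)$, then $H_{c\rho}a\subseteq G(\rho)$, and \eqref{Equiv} gives
$$\varphi_j(a\ot a'\ot dx)=\tilde\pi_j\bigl(a\ot e_j(a'\ot dx)\bigr)=\tilde\pi_j(a\ot a'\ot\iota dx)=0.$$
This proves (b$_j$).
\end{proof}

The same construction bounds the size of the cohomology at a given scale.

\begin{lem}\label{Rank}
For each $q\ge0$ there is a constant $K_q\ge1$ with the following property. Let $R\ge1$, and let $Z$ be the space of $q$-cocycles on $B^{K_qR}$ of width at most $L$. Let $Z_0\subseteq Z$ consist of those whose restriction to $B^R$ is the coboundary of a cochain of width at most $L+R$. Then
$$\dim(Z/Z_0)\le\bigl(2\vol(L+K_qR)/\vol(R)\bigr)^{q+1}.$$
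\end{lem}
\begin{proof}
Take $U^0=B^R$, $U^j=B$ for $j\ge1$, $\kappa_j=\kappa$, and $s=qcR+c(L+R)$. Then $\pi_0(h)=\vps(h)1$ and $\pi_j=\kappa d$ for $j\ge1$. As $\kappa$ takes values in the basis, $\zeta_j$ and $\varphi_j$ have width at most $R$. For $j\le q$ they take values in $A^{j+1}\ot B^{K_qR}$, where $K_q=(q+2)(c+2)$.

Put $N_0=T\ot1$ and $N_j=T\ot\kappa(H_{(c+2)R}N_{j-1})$. For $j\le q$ the space $N_j$ lies in the basis of $A^{j+1}\ot B^{K_qR}_j$, and $\dim N_j\le(\dim T)^{j+1}\vol(K_qR)^j$. We claim that
$$\varphi_j\bigl((H_{s-jcR}A_0)^{\ot(j+1)}\ot\bar B^R_j\bigr)\subseteq H_RN_j.$$
This is clear for $j=0$. If it holds for $j-1$, then by \eqref{Twist} the map $de_j=\varphi_{j-1}d$ sends $(H_{s-jcR}A_0)^{\ot j}\ot\bar B^R_j$ into $H_{2R}N_{j-1}$. The formula for $\tilde\pi_j$ now gives the claim for $j$.

Consider the linear map
$$(A^{q+1})^*\ot Z\to\Hom_\kk(N_q,H_L),\qquad\lambda\ot u\mapsto u_\lambda|_{N_q}.$$
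Let $\sum\lambda\ot u$ lie in its kernel, put $\psi=\sum u_\lambda$, and let $a\in A_0^{\ot(q+1)}$. The claim and Lemma \ref{Trace} give $\tr_a(\psi\varphi_q)=0$. By \eqref{Homotopy}, the restriction of $\sum\lambda(a)u$ to $B^R$ is therefore the coboundary of $\tr_a(\psi\zeta_{q-1})$. So the kernel maps to zero in $(A_0^{\ot(q+1)})^*\ot Z/Z_0$, and
$$(\dim A_0)^{q+1}\dim(Z/Z_0)\le\dim N_q\cdot\vol(L).$$
Lemma \ref{Tile}(i) finishes the proof.
\end{proof}

\section{A duality lemma for bar complexes}
Fix a nonprincipal ultrafilter on $\mathbb N$. Up to the end of Proposition \ref{Local}, $H$ and $\kk$ denote their ultrapowers. Modules, maps, radii and dimensions are \emph{internal}, that is, ultraproducts of sequences of ordinary ones. Homological degrees and the exponents $\alpha,\beta,\gamma$ remain standard. The preceding sections apply by {\L}o\'s's theorem. We also use saturation: an internal set covered by countably many internal sets is covered by finitely many of them.

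A \emph{cut} is an initial segment $I$ of the nonnegative hyperreals that contains $1$, is closed under addition and has countable cofinality. For a based module $F$ put $F_I=\bigcup_{r\in I}F(r)$. Changing sides through $S$ does not affect $F_I$ or $F^\vee_I$, so we do this freely.

A \emph{system over $I$} is a sequence $U^0\to U^1\to\cdots$, indexed by the standard integers, of complexes of based modules of hyperfinite rank, in which every complex and every map has width in $I$. It is \emph{exact} in degree $j$ if $\varinjlim U^i_I$ is. In that case, by saturation, for each $i$ and each $r\in I$ there are $i'$ and $r'\in I$ such that all cycles in $U^i_j(r)$ bound in $U^{i'}_{j+1}(r')$. For example, the complexes $B^r$, with $r$ running through a cofinal sequence in $I$, form a system which becomes exact when augmented by $\kk$.

Let $\kk\langle C\rangle$ be the tensor algebra on $C$. For each integer $N$ there is $\ell(N)\ge N$ with the following property: a $\kk\langle C\rangle$-module of dimension at most $N$ that is killed by the relations of $H$ of length at most $\ell(N)$ is an $H$-module. This is Hilbert's basis theorem applied to matrix entries. We take $\ell$ nondecreasing. If $H$ is finitely presented, we take $\ell(N)=N$ for large $N$.

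\begin{defn}
Let $D>0$ be a standard real number, let $X\ge1$, and let $Y$ be infinite. The pair $(X,Y)$ is \emph{admissible} if for every standard $\gamma>0$:
\begin{itemize}
\item[(A1)] $\vol(tX)\le t^D\vol(X)$ for all $t\ge Y^\gamma$;
\item[(A2)] $X\ge\ell(\lceil Y^\gamma\rceil)$.
\end{itemize}
Write $\sca\alpha=XY^\alpha$. For $\beta>0$, let $I(\beta)$ be the cut of all $r$ such that $r\le\sca\alpha$ for some $\alpha<\beta$.
\end{defn}

\begin{lem}\label{Vanish}
Assume \textup{(A1)}. Let $0<\alpha<\beta_1\le\dots\le\beta_{m+1}\le\gamma$, with $m(\beta_1-\alpha)>D\gamma$. Let $U^1\to\dots\to U^{m+1}$ be chain maps of complexes of based modules of hyperfinite rank. Suppose that
\begin{itemize}
\item[(i)] $U^1$ has width at most $\sca\alpha$, and each $U^j$, together with the map into it, has width in $I(\beta_j)$;
\item[(ii)] $\HH_j(U^j_{I(\beta_j)})\to\HH_j(U^{j+1}_{I(\beta_{j+1})})$ is zero for $1\le j\le m$.
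\end{itemize}
Then every $m$-cocycle $u$ on $U^{m+1}$ of width at most $\sca\gamma$ restricts to a coboundary on $U^1$.
\end{lem}
\begin{proof}
Put $U^0=U^1$, $\rho=\sca\alpha$ and $r=(2cm+1)\rho$. Choose $\alpha'\in(\alpha,\beta_1)$ with $m(\alpha'-\alpha)>D\gamma$. Divide the interval $[\sca{\alpha'},2\sca{\alpha'}]$ into steps of length $r$. By (A1), $\log\vol$ increases by only $O(\log Y)$ over the whole interval. So the interval contains some $R$ with
$$1-\vol(R-r)/\vol(R)\le Y^{\alpha-\alpha'+o(1)}.$$
Apply Lemma \ref{Tile} with this $R$, with $\eta=Y^{\alpha-\alpha'}$, and with $s=L+c\rho$, where $L=2c\sca\gamma$.

Choose $\kappa_0$ to be a linear section of $d$ on $d(U^0_1(cR))$, with values in $U^0_1(cR)$. For $1\le j\le m$, use (ii) to choose $\kappa_j$ so that $\pi_j$ kills the cycles in $U^j_j(w_j+cR)$. Extend each $\kappa_j$ by zero on a complement. Inductively we can take $w_j\in I(\beta_j)$. So Lemma \ref{Support} applies, and $\zeta_j$ and $\varphi_j$ have width at most $\sca\gamma$.

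Now apply Lemma \ref{Cover} with $M=A^m$, $M_0=A_0^{\ot m}$ and $G=G_m(2cm\rho)$. Here $M_1\subseteq A_1^{\ot m}$ and $G_m(r)\subseteq G[\rho]$. By (A1) and Lemma \ref{Tile}(ii),
$$\dim\frac{M_0}{M_0\cap G[L]}\le Y^{D\gamma+m(\alpha-\alpha')+o(1)}\dim M_0<\dim M_0.$$
Hence there is $0\ne a\in A^{m+1}$ with $H_La\subseteq A\ot G$. Choose $\lambda$ with $\lambda(a)=1$. Lemmas \ref{Support} and \ref{Trace} give $\tr_a(u_\lambda\varphi_m)=0$. By \eqref{Homotopy}, $u\iota$ is the coboundary of $\tr_a(u_\lambda\zeta_{m-1})$.
\end{proof}

The next lemma localises the following observation. If a nonzero finite-dimensional module embeds in a module of projective dimension $n$, then $H$ has injective dimension at most $n$.

\begin{lem}\label{Farrell}
Let $I\subseteq J$ be cuts. Let $(Q^i)$ be a system over $I$, concentrated in degrees $0,\dots,n$ and exact in positive degrees. Let $V$ be a module of hyperfinite dimension, and let $z:V\to(Q^0_0)_I$ be a linear map. Suppose that
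$$xz(v)-z(xv)\in d(Q^0_1)_I\quad(x\in C,\ v\in V),\qquad z(V)\not\subseteq d(Q^i_1)_J\quad\text{for all }i.$$
\begin{itemize}
\item[(i)] Let $(U^i)$ be an exact system over $I$. For all $i$ and $q$ there is $i'$ such that $\HH^q((U^{i'})^\vee_J)\to\HH^q((U^i)^\vee_J)$ is zero.
\item[(ii)] Suppose $\dim\HH^n((Q^i)^\vee_J)\le1$ for all $i$. For $r\in I$ and $q\ge n$ there is $r'\in I$ such that $\HH^q((B^{r'})^\vee_J)\to\HH^q((B^r)^\vee_J)$ is zero if $q>n$, and has rank at most one if $q=n$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Write $U=U^i$. We first construct, for a sufficiently late term $Q$ of the system, a chain map $\Theta:V\ot U\to Q\ot U$ in a prescribed finite range of degrees. Its components are homomorphisms $\Theta^k:V\ot U_j\to Q_k\ot U_{j-k}$.

Put $\Theta^0(v\ot x)=z(v)\ot x$ for $x\in\bar U$. By \eqref{Twist} and the hypothesis on $z$, the map $(1\ot d)\Theta^0-\Theta^0d$ sends the basis into $d(Q_1)_I\ot U_I$. Lifting it gives $\Theta^1$. Suppose $\Theta^0,\dots,\Theta^k$ have been chosen so that the commutator of their sum with the differentials has no components in $Q_0,\dots,Q_{k-1}$. Its component in $Q_k$ is then killed by $d\ot1$, and so is a boundary in a later term. This gives $\Theta^{k+1}$ if $k<n$, and completes the construction if $k=n$. Choose $r_0\in I$ such that $\Theta$ maps the basis into $Q(r_0)\ot U(r_0)$, and let $\rho\in I$ bound the width of $Q$.

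Put $i_n=i$ and $t_n=(c+1)r_0$. For $k=n,\dots,0$, choose $i_{k-1}>i_k$ and $t_{k-1}\in I$ such that $U^{i_k}(t_k)$ maps into $U^{i_{k-1}}(t_{k-1}-c\rho)$, and the cycles in $U^{i_k}_{q-k}(t_k)$ bound there. We show that $i'=i_{-1}$ works.

Let $u$ be a $q$-cocycle on $U^{i'}$ of width in $J$. For a large $L\in J$, choose $\lambda\in Q_0^*$ that kills $d(Q_1(L))$ but not $z(V)$, and put $\lambda_0=\lambda z$. If $L$ is large enough, then
$$u_\lambda(d\ot1)=0\ \text{ on }\bar Q_1\ot U^{i'}_q(t_{-1}),\qquad u_\lambda\Theta=u_{\lambda_0}.$$
The second equality holds because, by expanding words in $C$, $hz(v)-z(hv)\in d(Q_1(L))$ for all $h\in H$ that occur in the formula for $u_\lambda$ on the basis.

We now define homomorphisms $\omega_k:Q_k\ot U^{i_k}_{q-k-1}\to H$, for $0\le k\le n$, such that
$$\omega_0(1\ot d)=u_\lambda,\qquad\omega_k(1\ot d)=\omega_{k-1}(d\ot1)\quad(k\ge1),$$
where the $k$th equation is required on $\bar Q_k\ot U^{i_k}_{q-k}(t_k)$. The right-hand side vanishes on the cycles in this space. Indeed, these cycles bound in $U^{i_{k-1}}$, where we can use the preceding equation and \eqref{Twist}, or the cocycle condition if $k=0$. So the equation defines $\omega_k$ on a subspace of $\bar Q_k\ot U^{i_k}_{q-k-1}$. Extend it by zero on a complement, and then $H$-linearly. Its values on this basis lie in $H_{L'}$ for some $L'\in J$.

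With suitable signs, $\omega=\sum\pm\omega_k$ has coboundary $u_\lambda$ on $Q(r_0)\ot U(r_0)$. Hence $u_{\lambda_0}=(\omega\Theta)d$. Choose $v\in V$ with $\lambda_0(v)=1$. By Lemma \ref{Trace}, $u$ restricts to the coboundary of $\tr_v(\omega\Theta)$, whose width lies in $J$.

(ii) The argument above used exactness of $(U^i)$ only in degrees $q-n,\dots,q$. So it applies to the bar complexes when $q>n$. If $q=n$, use the augmented complex in the last step. Then $\omega_n$ is a map $Q_n\ot\kk\to H$, that is, an element of $(Q_n)^\vee_J$. Keeping only $\omega_0,\dots,\omega_{n-1}$ in $\omega$, we find that the restriction of $u$ is cohomologous to
$$\pm\tr_v\bigl(\omega_n(1\ot\vps)\Theta\bigr).$$
As $(1\ot\vps)\Theta:V\ot B^r\to Q$ is a chain map, this expression is a coboundary whenever $\omega_n$ is. Any two cocycles can be treated with the same $\lambda$ and $v$, so their restrictions are linearly dependent in cohomology.
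\end{proof}

Fix an admissible pair. For $0<\alpha<\beta$ put
$$\cC^\alpha=(B^{\sca\alpha})^\vee,\qquad\bH^i(\alpha,\beta)=\HH^i(\cC^\alpha_{I(\beta)}).$$
For $0<\alpha'<\alpha<\beta\le\beta'$, restriction gives a \emph{transition map} $\bH^i(\alpha,\beta)\to\bH^i(\alpha',\beta')$.

We will use the following consequence of Lemma \ref{Vanish}. Suppose $\alpha_1>\dots>\alpha_{m+1}>0$ and $\alpha_1<\beta_1\le\dots\le\beta_{m+1}$, with $m(\beta_1-\alpha_1)>D\beta_{m+1}$. Then
\begin{equation}\label{Nonzero}
\bH^{m-j}(\alpha_j,\beta_j)\to\bH^{m-j}(\alpha_{j+1},\beta_{j+1})\ \text{ is nonzero for some }1\le j\le m.
\end{equation}
Otherwise, apply the lemma to $U^j=\cC^{\alpha_j}$, with cochains of degree $m-i$ placed in degree $i$. The identity of $U^{m+1}_m=H$ is an $m$-cocycle, so it would restrict to a coboundary. This says that $1\in d(B_1)$, which is false.

Taking $m=\lfloor D\rfloor+1$, all $\beta_j=1$ and $\alpha_1$ small, we see that some transition map of degree at most $D$ is nonzero. Let $n(X,Y)$ be the least degree of a nonzero transition map. There are no nonzero $0$-cocycles, so $1\le n(X,Y)\le D$.

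\begin{prop}\label{Local}
Put $n=n(X,Y)$, and let $0<\alpha_*'<\alpha_*\le\beta_*<\beta^*\le\infty$. Suppose $z_*$ is an $n$-cocycle on $B^{\sca{\alpha_*}}$, of width at most $\sca{\beta_*}$, which is nonzero in $\bH^n(\alpha_*',\beta)$ for all $\beta$ in the interval $\Omega=(\beta_*,\beta^*)$. Then the following hold for all $\alpha'<\alpha<\beta\le\beta'$ in $\Omega$.
\begin{itemize}
\item[(i)] The map $\bH^i(\alpha,\beta)\to\bH^i(\alpha',\beta')$ has rank one if $i=n$, and is zero otherwise.
\item[(ii)] There is an $n$-cocycle on $B^{\sca\alpha}$, of width at most $\sca\beta$, whose restriction to $B^{\sca{\alpha'}}$ is not the coboundary of any cochain.
\item[(iii)] The map $\HH_j(B^{\sca{\alpha'}}_{I(\beta)})\to\HH_j(B^{\sca\alpha}_{I(\beta)})$ is zero for $j\ge1$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1: a finite-dimensional module.} Choose $\alpha_0\in(\alpha_*',\alpha_*)$, put $L=\sca{\beta_*}$, and restrict $z_*$ to $B^{\sca{\alpha_0}}$. Let $\cD_j$ be the space of coboundaries of cochains on this complex of width at most $3L+j$. Then $\cD_jC\subseteq\cD_{j+1}$. By Lemma \ref{Rank} and (A1), the space $z_*H_L$ has dimension at most $N=\lceil Y^\gamma\rceil$ modulo $\cD_0$, for some $\gamma$. By (A2), $N+\ell(N)\le L$. So there is $i\le N$ with
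$$z_*H_{i+1}\subseteq z_*H_i+\cD_0.$$

Let $V_0$ be a complement to $z_*H_i\cap\cD_0$ in $z_*H_i$. Right multiplication by $C$, taken modulo $\cD_0$, makes $V_0$ a right $\kk\langle C\rangle$-module. On words of length $j$, this action agrees with multiplication in $H$ modulo $\cD_j$. Let $V'$ be the submodule generated by the images of the relations of length at most $\ell(N)$. Since $\dim V_0\le N$, words of length at most $N$ suffice to generate it, and so $V'\subseteq\cD_L$.

Now $V=V_0/V'$ is an $H$-module, by the definition of $\ell$. A linear section $z:V\to V_0$ satisfies
$$z(v)x-z(vx)\in\cD_L\quad(x\in C),\qquad z_*\in z(V)+\cD_L.$$

\emph{Step 2: proof of \textup{(i)}.} Let $\alpha_0>\alpha_1>\cdots$ converge to $\alpha_*'$. Let $Q^i$ consist of the cochains of $\cC^{\alpha_i}$ of degree at most $n$, with degree $n-j$ placed in degree $j$. By the minimality of $n$, this system is exact in positive degrees over $I(\alpha)$. By Step 1 and the hypothesis on $z_*$, Lemma \ref{Farrell} applies with $I=I(\alpha)$ and $J=I(\beta)$. Moreover $\HH^n((Q^i)^\vee_J)=\kk$, by \eqref{Deg0}. Part (ii) of that lemma, with $r=\sca{\alpha'}$, shows that the transition map is zero for $i>n$ and has rank at most one for $i=n$. For $i<n$ it is zero by minimality.

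Suppose it were also zero for $i=n$. Fix an exponent in $(\alpha,\beta)$, and then a large $m$. Form a chain of $m$ transition maps, with all parameters in $\Omega$, that starts at this exponent and has the given map in position $m-n$. Every map in \eqref{Nonzero} would then vanish, which is impossible.

\emph{Step 3: an exact system.} Let $z$ be an $n$-cocycle on $B^{\sca\alpha}$, of width in $I(\beta)$, which is nonzero in $\bH^n(\alpha',\beta)$. Choose exponents $\alpha_i\le\alpha$ strictly decreasing to $\alpha'$, and $\beta_i$ strictly increasing to $\beta$. By (i), the cohomology of $\varinjlim\cC^{\alpha_i}_{I(\beta)}$ is one-dimensional and spanned by $z$. The action of $C$ on this line satisfies all standard relations, so it defines a one-dimensional $H$-module $V$. As in Step 2, $V$, $z$ and the truncations of the $\cC^{\alpha_i}$ are data for Lemma \ref{Farrell} over $I(\beta)$, after discarding initial terms.

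Regard these objects as left modules. After passing to a subsequence of the $\alpha_i$, there are compatible chain maps
$$\tau_i:V\ot B^{\sca{\beta_i}}\to\cC^{\alpha_i}[n]$$
of width in $I(\beta)$ which send the generator in degree $0$ to $z$. They are constructed as in the comparison theorem for resolutions. One extends $\tau_{i-1}$ to the new part of the basis, one degree at a time, and uses exactness to remove each obstruction in a later term. Only the degrees $0,\dots,n+1$ are involved. The limit of the $\tau_i$ is a quasi-isomorphism. Hence the mapping cones $\cT^i$ form an exact system over $I(\beta)$.

\emph{Step 4: proof of \textup{(ii)}.} Choose $\alpha''<\alpha'$ and $\beta''>\beta$ in $\Omega$. By (i) there is a cocycle $z$ on $B^{\sca\alpha}$, of width in $I(\beta)$, which is nonzero in $\bH^n(\alpha'',\beta'')$. Suppose its restriction to $B^{\sca{\alpha'}}$ is the coboundary of a cochain $y$. Choose $y$ of least integer width $L_0$; this is possible because the condition is internal. Then $L_0\notin I(\beta'')$.

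Put $Y_1=L_0/X$. The pair $(X,Y_1)$ satisfies (A1). Let $J$ be the cut $I(1)$ for this new pair. Then $L_0\notin J$, and every element of the old cut $I(\beta)$ is at most $XY_1^\theta$, for a fixed standard $\theta\in(\beta/\beta'',1)$.

Form $(\cT^i)$ as in Step 3 for the exponents $\alpha''<\alpha<\beta$, with all $\alpha_i\le\alpha'$. Take the data for Lemma \ref{Farrell} from the exponents $\alpha'<\alpha<\beta$. They satisfy the hypothesis on $J$, by the minimality of $L_0$. So each term of $(\cT^i)$ maps to a later term by a map whose transpose is zero on cohomology over $J$, in any prescribed degree.

Choose $m$ with $m(1-\theta)>2D$. Applying the last observation $m$ times, we obtain a chain
$$(\cT^{i_m})^\vee\to\dots\to(\cT^{i_1})^\vee\to(\cT^0)^\vee$$
satisfying Lemma \ref{Vanish} for the pair $(X,Y_1)$, with exponents $\theta$, $\beta_j=1$ and $\gamma=2$. Here the dual of $\cT_1$ is placed in degree $m$. The cochain $y$ and the generator of $V\ot B_0$ together form a cycle in $\cT^0_1(XY_1^2)$. By the lemma, this cycle bounds in $\cT^{i_m}$. Then the generator of $V\ot B_0$ is a boundary in $V\ot B$, which is impossible since $V\ot B$ resolves $V$.

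\emph{Step 5: proof of \textup{(iii)}.} Use the system of Step 3, and take all homology over $I(\beta)$. Up to shifts, there are compatible exact sequences
$$0\to(V\ot B^{\sca{\beta_i}})^\vee\to(\cT^i)^\vee\to B^{\sca{\alpha_i}}\to0.$$
The connecting map takes $\HH_j$ of the last term to $\HH^{n-j}$ of the first. The first term is $\cC^{\beta_i}$ twisted by a winding automorphism, and winding automorphisms preserve every $H_r$. So for $j\ge1$ its transition maps in degree $n-j$ are zero.

A $j$-cycle of $B^{\sca{\alpha'}}$ defines compatible classes in all the $B^{\sca{\alpha_i}}$. Their images under the connecting maps therefore vanish, and each of them lifts to the homology of $(\cT^i)^\vee$. By Lemma \ref{Farrell}(i) with $I=J=I(\beta)$, for large $i$ this lift dies in $(\cT^0)^\vee$. So the cycle bounds in $B^{\sca{\alpha_0}}\subseteq B^{\sca\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
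We return to the original $H$. For an integer $K\ge2$, put $f(r)=f_K(r)=Kr$ in case (i) and $f(r)=r^{1+1/K}$ in case (ii). Given $r$, set $Y=f(r)/r$ and $X=r/Y$.

\emph{Step 1: admissible pairs.} There are a constant $D$ and a function $r_0(K)$ such that $(X,Y)$ is admissible whenever $K$ is infinite and $r\ge r_0(K)$.

In case (i), choose $D$ such that $\vol(tX)\le t^D\vol(X)$ for all $X\ge1$ and $t\ge2$, and require $X\ge\ell(K^K)$. In case (ii), let $\delta$ be the limit and put $D=\delta+1$. If $X$ is large in terms of $K$, then $\vol(tX)\le t^D\vol(X)$ for all $t\ge X^{1/K^2}$, which gives (A1). Condition (A2) holds because $Y=r^{1/K}$ and $\ell(N)=N$ for large $N$.

In both cases we also require $Y\ge K$. For infinite $K$ and standard $j$ we have $f^j(r)=\sca{j+1+o(1)}$.

\emph{Step 2: the dimension.} Let $\Pi_i(r,K)$ be the following statement: some $i$-cocycle on $B^{f(r)}$, of width at most $f^2(r)$, does not restrict to a coboundary on $B^r$. Let $n$ be the least $i\le D$ such that, for infinitely many $K$, the statement $\Pi_i(r,K)$ holds for arbitrarily large $r$. If there is no such $i$, put $n=\lfloor D\rfloor+1$.

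For all large $K$ there is then $r_1(K)$ such that $\Pi_i(r,K)$ fails whenever $i<n$ and $r\ge r_1(K)$. Enlarge $r_0(K)$ so that $r\ge r_0(K)$ implies $X\ge r_1(K')$ for all $K'\le K^K$ at which $r_1$ is defined. We claim that
\begin{equation}\label{Minimal}
n(X,Y)\ge n\qquad\text{for infinite $K$ and }r\ge r_0(K).
\end{equation}

Indeed, a nonzero transition map of degree $i=n(X,Y)$ supplies the hypothesis of Proposition \ref{Local} for some interval $\Omega$. Take $\alpha'\in\Omega$ and a small standard $\epsilon>0$, and apply part (ii) of the proposition with $\alpha=\alpha'+1.1\epsilon$ and $\beta=\alpha'+1.9\epsilon$. This gives $\Pi_i(\sca{\alpha'},K')$, where $K'=\lfloor K^\epsilon\rfloor$ in case (i) and $K'=\lfloor K/\epsilon\rfloor$ in case (ii). Since $K'$ is infinite and $\sca{\alpha'}\ge r_1(K')$, we get $i\ge n$. In particular $n\le D$, so the first alternative in the definition of $n$ occurs.

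\emph{Step 3: passing to the next scale.} Fix $q>n$. We claim that for all sufficiently large $K$ and all $r\ge r_0(K)$, the statement $\Pi_n(r,K)$ implies the following.
\begin{itemize}
\item[(a)] $\Pi_n(f^j(r),K)$ holds for $j=3,4,5$.
\item[(b)] For $i\le q$, the $i$-cocycles on $B^{f^4(r)}$ of width at most $f^8(r)$ have zero image in $\HH^i((B^{f^3(r)})^\vee)$ if $i\ne n$, and image of dimension at most one if $i=n$.
\item[(c)] In degrees at most $q$, there is a chain map $B^{f^5(r)}\to B^{f^4(r)}$, of width at most $f^6(r)$, which is the identity on $B^{f^3(r)}$.
\end{itemize}
By {\L}o\'s's theorem it suffices to treat infinite $K$. Then $\Pi_n(r,K)$ and \eqref{Minimal} give $n(X,Y)=n$, and Proposition \ref{Local} applies with $\Omega=(3.5,\infty)$. Its parts (ii) and (i) give (a) and (b) respectively.

For (c), choose $4<\alpha_1<\dots<\alpha_q<5$. Define the map to be the identity on the basis of $B^{f^3(r)}$, which includes all of degree $0$. Extend it to a complementary part of the basis one degree at a time, with values in $B^{\sca{\alpha_j}}_{I(6.5)}$ in degree $j$. This is possible in degree $1$ by \eqref{Deg0}, and in higher degrees by Proposition \ref{Local}(iii).

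\emph{Step 4: the trivial module.} By the definition of $n$, we can fix standard $K$ and $r$ to which Step 3 applies and for which $\Pi_n(r,K)$ holds. Put $s_j=f^j(r)$, so that $s_{j+1}\ge2s_j$. By (a) and induction, $\Pi_n(s_j,K)$ holds for all $j\ge3$. By (c), for each $j\ge6$ there is a chain map $\psi_j:B^{s_{j+2}}\to B^{s_{j+1}}$ in degrees at most $q$, of width at most $s_{j+3}$, which is the identity on $B^{s_j}$. The infinite composite
$$g=\psi_6\psi_7\psi_8\cdots:B\to B^{s_7}$$
is therefore well defined in these degrees. It is the identity on $B^{s_6}$, and its restriction to $B^{s_j}$ has width at most $2s_{j+2}$.

Followed by the inclusion into $B$, the map $g$ lifts the identity of $\kk$. So for $i<q$ the functor $\Ext^i_H(\kk,-)$ is a direct summand of $\HH^i(\Hom_H(B^{s_7},-))$, and it commutes with direct limits. As $q$ is arbitrary, K.~S.~Brown's criterion \cite{KB} shows that $\kk$ has a resolution $P$ by finitely generated projective modules.

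For $i<q$, every class in $\Ext^i_H(\kk,H)$ has a representative of the form $ug$, where $u$ is a cocycle on $B^{s_7}$. For large $j$, the restriction of $ug$ to $B^{s_j}$ has width at most $s_{j+4}$. Restriction to $B^{s_{j-1}}$ is injective on $\Ext^i_H(\kk,H)$, because it is split by $g$. So (b), applied at $s_{j-4}$, shows that $\Ext^i_H(\kk,H)$ is zero for $i\ne n$ and has dimension at most one for $i=n$.

Finally, let $z$ be a cocycle given by $\Pi_n(s_6,K)$. Then $zg$ is a cocycle on $B$ whose restriction to $B^{s_6}$ is not a coboundary. Thus $V=\Ext^n_H(\kk,H)$ is one-dimensional.

\emph{Step 5: the injective dimension.} The module $V$ embeds in $M=\operatorname{coker}(P_{n-1}^\vee\to P_n^\vee)$, and $M$ has projective dimension at most $n$ by Step 4. Regard $V$ and $M$ as left modules. The inclusion $V\ot H\to M\ot H$ splits, since its cokernel is free.

Let $N$ be any module and let $u\in\Ext^i_H(N,H)$ with $i>n$. The class $V\ot u$ is the restriction of a class in $\Ext^i_H(M\ot N,V\ot H)$, namely $M\ot u$ followed by the splitting. That group is zero, because $M\ot N$ has projective dimension at most $n$. As $V\ot-$ is an equivalence, $u=0$. So ${}_HH$ has injective dimension $n$. The statements for right modules follow by applying the anti-automorphism $S$.
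\end{proof}

\section{Applications to noetherian Hopf algebras and Hopf domains}
We now combine Theorem \ref{Main} with the results of \cite{BZ,LOWY}. For an AS-Gorenstein Hopf algebra of dimension $d$, let $\xi$ and $\phi$ be the left and right winding automorphisms given by the character of $\Ext^d_H(\kk,H)$. Recall that $H$ is \emph{twisted Calabi-Yau} if it has a bounded resolution by finitely generated projective $H^e$-modules, and $\Ext^*_{H^e}(H,H^e)$ is concentrated in one degree, where it is $H$ twisted by an automorphism.

\begin{thm}\label{CY}
Let $H$ satisfy the hypotheses of Theorem \ref{Main}, and let $d$ be its injective dimension.
\begin{itemize}
\item[(i)] $H$ has a resolution by finitely generated projective $H^e$-modules.
\item[(ii)] $\Ext^i_{H^e}(H,H^e)=0$ for $i\ne d$, and $\Ext^d_{H^e}(H,H^e)\cong H^{S^2\xi}$.
\item[(iii)] $H$ is twisted Calabi-Yau if and only if its global dimension is finite.
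\item[(iv)] If $H$ is noetherian, then ${}^{S^2\xi}H[d]$ is a rigid dualising complex, and $S^4$ equals $\phi\xi^{-1}$ up to an inner automorphism.
\end{itemize}
\end{thm}
\begin{proof}
By \cite[Lemma 2.4 and Theorem 2.5]{LOWY}, a resolution of $\kk$ by finitely generated projective modules yields (i), together with isomorphisms $\Ext^i_{H^e}(H,H^e)\cong\Ext^i_H(\kk,H)\ot H^{S^2}$. Theorem \ref{Main} then gives (ii).

The global dimension of $H$ is the projective dimension of $\kk$. It also equals the projective dimension of $H$ over $H^e$, by \cite[Lemma 2.2]{LOWY} and the fact that a bimodule resolution of $H$ induces a resolution of $\kk$. So (iii) follows from (i) and (ii). Part (iv) holds for every noetherian AS-Gorenstein Hopf algebra, by \cite[Theorems 3.1 and 3.3]{LOWY}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{Noeth} and \ref{Domain}]
A noetherian algebra has finite uniform dimension. A domain of polynomial growth contains no free subalgebra on two generators, so it is an Ore domain \cite{Ja} and has uniform dimension one. Now apply Theorems \ref{Main} and \ref{CY}.
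\end{proof}

A noetherian Hopf algebra of finite Gelfand-Kirillov dimension is affine \cite[Corollary 0.3]{HTWZ}. For such Hopf algebras, a positive answer to the following question about growth alone would therefore settle Question \ref{Brown}.

\begin{question}
Does every noetherian Hopf algebra of finite Gelfand-Kirillov dimension satisfy condition (i) of Theorem \ref{Main}?
\end{question}

\end{document}
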